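\documentclass{amsart}

\usepackage[left=25mm,right=25mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{mathpazo}
\usepackage{microtype}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\LL}{{\mathbf L}}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\MRG}{\mathcal{MRG}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\x}{{\mathbf x}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Li}{Li}

\begin{document}

\title{The exact difference between the Weil--Petersson and Kontsevich forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spine of a hyperbolic surface with geodesic boundary is a metric ribbon graph. Do and Mondello showed that, under this correspondence, the rescaled Weil--Petersson form tends to Kontsevich's form as the boundary lengths grow. We prove that for all boundary lengths the difference between the two forms is exactly the Weil--Petersson form of an associated surface with cusps. This gives the sharp rate of convergence and the next term of the expansion. It also shows that the Weil--Petersson measure dominates the Kontsevich measure. Uniformly in the genus $g$ and the number $n$ of boundary components, the ratio of the two measures tends to $1$ in mean if and only if the total boundary length is large compared with $(3g-3+n)^{3/2}$.
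\end{abstract}

\maketitle

\section{Introduction} \label{introduction}

Write ${\mathcal M}_{g,n}(\LL)$ for the moduli space of genus $g$ hyperbolic surfaces whose $n \geq 1$ labelled geodesic boundary components have lengths $\LL = (L_1, \ldots, L_n) \in \R_+^n$, and write $\omega_\LL$ for its Weil--Petersson form. The value $\LL = \mathbf 0$ refers to surfaces with cusps. Throughout, we put
\[
d = 3g-3+n \qquad \text{and} \qquad |\LL| = L_1 + \cdots + L_n,
\]
and we assume that $d \geq 1$. The spine construction of Bowditch and Epstein \cite{bow-eps} identifies ${\mathcal M}_{g,n}(\LL)$ with the space $\MRG_{g,n}(\LL)$ of metric ribbon graphs with perimeters $\LL$. The latter is a union of polyhedral cells, on which the edge lengths $\ell_1, \ell_2, \ldots$ are coordinates, and it carries Kontsevich's 2-form $\Omega_K$ \cite{kon}. For fixed $\x$, let
\[
f_N \colon \MRG_{g,n}(\x) \to {\mathcal M}_{g,n}(N\x)
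\]
send a graph $\Gamma$ to the surface whose spine is $N\Gamma$. Do \cite[Theorem 2]{do} and Mondello \cite{mon} proved that $N^{-2} f_N^* \omega_{N\x}$ converges to $\Omega_K$ at each trivalent graph as $N \to \infty$.

This limit has since been studied and applied in \cite{abcglw, ara-cal, bcdgw}, and the lack of uniform bounds for the density $J$ of the Weil--Petersson measure with respect to the Kontsevich measure is pointed out in \cite{bcdgw}. The strongest estimate that we know is due to Talbott \cite{tal}. He shows that $J = 1 + O(\exp(-\delta/2))$ when the shortest edge length $\delta$ is large, with constants depending on $g$, $n$ and the ratios of the boundary lengths.

We replace the limit by an identity. Each edge of the spine is dual to a geodesic arc that meets the boundary orthogonally at both ends. If this arc has length $a_i$, put
\[
\lambda_i = \cosh \frac{a_i}{2}.
\]
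Reading these numbers as Penner's lambda lengths \cite{pen1} produces, from a surface $S$ with boundary, a surface $\Pi(S)$ with cusps. For a trivalent ribbon graph, let $B$ be the skew-symmetric matrix that records the oriented adjacency of its edges.

\begin{theorem} \label{exact}
For every $\LL \in \R_+^n$, the map $\Pi \colon {\mathcal M}_{g,n}(\LL) \to {\mathcal M}_{g,n}(\mathbf 0)$ is a homeomorphism of orbifolds. It is real analytic on each closed cell, and there
\[
\omega_\LL = \Omega_K + \Pi^* \omega_{\mathbf 0}, \qquad \text{where} \qquad \Pi^* \omega_{\mathbf 0} = 2 \sum_{i<j} B_{ij} \, d\log\lambda_i \wedge d\log\lambda_j.
\]
\end{theorem}

This is a version, at the level of differential forms, of Mirzakhani's formula $[\omega_\LL] = \frac12 \sum L_p^2 \psi_p + 2\pi^2\kappa_1$ \cite{mir}. The second summand turns out to be positive relative to the first, and its size can be bounded on both sides with absolute constants.

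\begin{theorem} \label{positivity}
At every surface with trivalent spine, there are numbers $\nu_1, \ldots, \nu_d > 0$ and linear coordinates $p_k, q_k$ on the tangent space such that
\[
\Omega_K = \sum_{k=1}^d dp_k \wedge dq_k \qquad \text{and} \qquad \omega_\LL = \sum_{k=1}^d (1+\nu_k) \, dp_k \wedge dq_k.
\]
In particular, $J = \prod (1+\nu_k) > 1$. If $\delta$ is the length of the shortest edge, then $\nu_k \leq 16/\sinh^2 \delta$ for all $k$. Moreover,
\[
\frac{1}{36} \sum_{i<j} B_{ij}^2 \exp(-\ell_i-\ell_j) \; \leq \; \sum_{k=1}^d \nu_k \; \leq \; \sum_{i<j} \frac{B_{ij}^2}{\sinh \ell_i \sinh \ell_j}.
\]
\end{theorem}

So at a trivalent graph with edge lengths $e_i$, the error in the theorem of Do and Mondello has exact order $\exp(-N \min (e_i+e_j))$, where the minimum is over pairs with $B_{ij} \neq 0$. The next result extends the convergence to all cells, and hence to all combinatorial cycles. It also identifies the second term of the expansion, which is supported on the Witten cycle $W$ of graphs with a vertex of degree five. We orient the top-dimensional cells by $\Omega_K^d$ and the cells of $W$ by $\Omega_K^{d-1}$.

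\begin{theorem} \label{expansion}
Fix $\x \in \R_+^n$.
\begin{enumerate}
\item[(a)] On each open cell of $\MRG_{g,n}(\x)$, of any dimension, the restriction of $N^{-2} f_N^*\omega_{N\x} - \Omega_K$ has coefficients $O(\exp(-N\delta))$ with respect to the edge lengths. Here $\delta$ is the shortest edge length, $N\delta \geq 1$, and the constant depends only on $g$ and $n$.
\item[(b)] Suppose that none of the sums $\pm x_1 \pm \cdots \pm x_n$ is zero. For every compactly supported piecewise smooth $(2d-2)$-form $\phi$,
\[
\lim_{N \to \infty} \int_{\MRG_{g,n}(\x)} \left( f_N^* \omega_{N\x} - N^2 \Omega_K \right) \wedge \phi = \frac{\pi^2}{6} \int_W \phi.
\]
\end{enumerate}
\end{theorem}

Finally, we compare the measures $\mu_{WP} = \omega_\LL^d/d!$ and $\mu_K = \Omega_K^d/d!$ globally. Let $V$ and $V_K$ be their total masses. Put $P_\LL = \mu_{WP}/V$ and $Q_\LL = \mu_K/V_K$, and let $\dTV(P,Q) = \sup_U |P(U)-Q(U)|$. The comparison is governed by the ratio of intersection numbers
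\[
\epsilon = \epsilon_{g,n}(\LL) = 2\pi^2 \, \frac{\int_{\M_{g,n}} \kappa_1 \exp \Psi}{\int_{\M_{g,n}} \exp \Psi}, \qquad \text{where} \qquad \Psi = \frac12 \sum_{p=1}^n L_p^2 \psi_p.
\]

\begin{theorem} \label{measures}
The following hold for all $g$, $n$ and $\LL$.
\begin{enumerate}
\item[(a)] $\displaystyle \epsilon \; \leq \; \int |J-1| \, dQ_\LL \; = \; \frac{V}{V_K} - 1 \; \leq \; \exp(\epsilon) - 1$.
\item[(b)] $\displaystyle \frac{4\pi^2}{5} \frac{d^3}{|\LL|^2} \; \leq \; \epsilon \; \leq \; 40\pi^2 \frac{d^3}{|\LL|^2}$.
\item[(c)] $\dTV(P_\LL, Q_\LL) \leq \epsilon$. If $\epsilon \leq \frac12$, then $\dTV(P_\LL, Q_\LL) \geq \epsilon - C \epsilon^2 \log^2 \epsilon$ for an absolute constant $C$.
\end{enumerate}
\end{theorem}

Thus, along any sequence $(g,n,\LL)$, the density $J$ tends to $1$ in mean if and only if $|\LL|/d^{3/2} \to \infty$. No assumption is made on the individual boundary lengths. Since $\epsilon_{g,n}(N\LL) = \epsilon_{g,n}(\LL)/N^2$, the theorem also shows that
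\[
\sup_{N \geq 1} \dTV(P_{N\LL}, Q_{N\LL}) \asymp \min \left( 1, \frac{d^3}{|\LL|^2} \right),
\]
with absolute constants. We do not prove a lower bound for the single distance $\dTV(P_\LL, Q_\LL)$ when $\epsilon$ is large.

Several earlier ideas enter the proofs. The symmetry and definiteness of the matrix $H$ in Lemma~\ref{hessian} are due to Luo \cite{luo}. The quantities $\cosh(a_i/2)$ appear in the work of Ushijima \cite{ush} and Mondello \cite{mon}, and Guo \cite{guo} studied their rescaling. Our proof that $\Pi$ is a homeomorphism adapts the discrete uniformisation argument of Gu, Luo, Sun and Wu \cite{glsw}, and we claim no novelty for that method. Budd and Curien \cite{bud-cur} and Budd, Meeusen and Zonneveld \cite{bmz} obtained exact descriptions of the Weil--Petersson measure in genus zero, using the spine relative to one distinguished cusp. The second of these papers proceeds, as we do, by computing shear coordinates from a spine. The constant in Theorem~\ref{expansion}(b) agrees with Penner's theorem \cite{pen2} that $W$ is dual to $12\kappa_1$.

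The paper is arranged as follows.
\begin{itemize}
\item Section~\ref{background} fixes conventions and states the results that we quote.
\item Section~\ref{spine} examines the geometry of a surface near the vertices of its spine and constructs the homeomorphism $\Pi$.
\item Section~\ref{form} computes the Weil--Petersson form and proves Theorems~\ref{exact}, \ref{positivity} and \ref{expansion}.
\item Section~\ref{applications} combines these results with intersection theory to prove Theorem~\ref{measures}.
\end{itemize}

\section{Background} \label{background}

\subsection{The combinatorial moduli space}

We usually work with marked surfaces and marked graphs. All constructions commute with the mapping class group.

Let $G$ be a trivalent ribbon graph of type $(g,n)$, with edge set $E$. Orient each face as the boundary of the thickened graph. Every corner of a face then leads from one half-edge to another, and we number the half-edges at a vertex so that its corners are $(1,2)$, $(2,3)$ and $(3,1)$. Define $B_{ij}$ to be the number of corners from edge $i$ to edge $j$, minus the number from $j$ to $i$. Then $\sum_j |B_{ij}| \leq 4$, and the row of a loop is zero. Let $A \colon \R^E \to \R^n$ send edge lengths to perimeters. By \cite[Section 4]{do}, the transpose $A^t$ is injective and $\ker B = \im A^t$. Hence $\im B = \ker A$, and this space has dimension $2d$.

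List the sides of each face in order, starting anywhere. For $\xi, \eta \in \ker A$, put
\[
\Omega(\xi, \eta) = \frac12 \sum_{\text{faces}} \; \sum_{a<b} (\xi_a \eta_b - \xi_b \eta_a),
\]
where $\xi_a$ denotes the coordinate of $\xi$ at the edge carrying side $a$. Kontsevich's form $\Omega_K$, normalised as in \cite{abcglw}, is the pullback of $\Omega$ by the edge lengths.

Let $\xi \in \R^E$. At the corner between sides $a$ and $a+1$ of a face, put $y_a(\xi) = \xi_a + \xi_{a+1} - \xi_*$, where $*$ denotes the third half-edge at that vertex. The definition of $B$ gives
\begin{equation} \label{telescope}
(B\xi)_a = y_a(\xi) - y_{a-1}(\xi).
\end{equation}
The next identity is used in \cite{do}. We include a proof in order to fix the constant.

\begin{lemma} \label{kontsevich}
If $\xi \in \R^E$ and $\eta \in \ker A$, then $\Omega(B\xi, \eta) = 2 \, \xi \cdot \eta$.
\end{lemma}

\begin{proof}
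By \eqref{telescope}, and because $\sum \eta_b = 0$ around a face, each face contributes
\[
\frac12 \sum_b \eta_b (y_{b-1} + y_b - 2y_0) = \frac12 \sum_a y_a (\eta_a + \eta_{a+1}).
\]
The three corners at a vertex therefore contribute $\frac12 \sum_{\text{cyc}} (\xi_1+\xi_2-\xi_3)(\eta_1+\eta_2) = \xi_1\eta_1 + \xi_2\eta_2 + \xi_3\eta_3$ in total. Each edge has two ends, and the result follows.
\end{proof}

\subsection{Moduli spaces of hyperbolic surfaces}

Let $\T_{g,n}(\LL)$ denote Teichm\"uller space and let $\T$ be the union of these spaces over $\LL \in \R_+^n$. On a surface in $\T$, the arcs dual to the edges of $G$ have geodesic representatives orthogonal to the boundary. Following \cite{do}, we call them \emph{intercostals}. They cut the surface into right-angled hexagons, one for each vertex, and their lengths $a_i$ are real analytic coordinates on $\T$. We put
\[
\lambda_i = \cosh \frac{a_i}{2} \qquad \text{and} \qquad u_i = \log \lambda_i.
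\]
For a half-edge $h$, add the lengths of the two boundary sides of the hexagon that touch the intercostal of $h$, subtract the length of the third boundary side, and call the result $2w_h$. If the edge $i$ consists of $h$ and $h'$, put $\ell_i = w_h + w_{h'}$. Then $A\ell = \LL$.

The spine of a surface is the set of points with more than one shortest path to the boundary. The shortest paths from its vertices are called \emph{ribs}. The length assigned to an edge of the spine is the length of its projection to the boundary.

\begin{proposition}[\cite{bow-eps, ush, luo}; see \cite{mon}] \label{cells}
Taking the spine gives a homeomorphism ${\mathcal M}_{g,n}(\LL) \to \MRG_{g,n}(\LL)$. The spine of $S \in \T$ is obtained from $G$ by contracting edges if and only if $\ell_i \geq 0$ for all $i$. In this case, the contracted edges are those with $\ell_i = 0$, and the remaining edges have lengths $\ell_i$. Every non-negative vector $\ell$ whose zero set contains no cycle occurs exactly once.
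\end{proposition}

We call $\{\ell \geq 0\} \subseteq \T$ the \emph{closed cell} of $G$. Since $d \geq 1$, the non-trivalent cells of $\MRG_{g,n}(\LL)$ have positive codimension.

Next, we recall shear coordinates. In the universal cover, replace each intercostal by the geodesic that joins the forward endpoints of the two boundary lines that it connects. This gives an ideal triangulation which spirals towards the boundary. On a surface with cusps, take the usual ideal triangulation dual to $G$. Suppose that a boundary line, or a horocycle, runs alongside the edge $i$ from the vertex $v$ to the vertex $v'$. The incircles of the triangles of $v$ and $v'$ touch their common side at points $m_v$ and $m_{v'}$. The shear $z_i$ is the signed distance from $m_v$ to $m_{v'}$, measured towards the forward endpoint of that line or towards that cusp.

\begin{proposition}[\cite{foc}, \cite[Theorem 2.5]{che-pen}; see also \cite{soz-bon}] \label{shear-form}
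For $\LL \in \R_+^n$ or $\LL = \mathbf 0$, the shears give a real analytic diffeomorphism $z \colon \T_{g,n}(\LL) \to \{ z \in \R^E \mid Az = \LL \}$, and $\omega_\LL = z^*\Omega$.
\end{proposition}

This is usually expressed by saying that the Poisson bracket $\{z_i, z_j\}$ is a universal constant times $B_{ij}$, which is equivalent by Lemma~\ref{kontsevich}. The constant depends on conventions, and ours is that of \cite{do, mir}. Indeed, if one had $\omega_\LL = c \, z^*\Omega$, then the argument below would give $c \, \Omega_K$ as the limit in Do's theorem. Example~\ref{torus} provides a separate check.

Lastly, a \emph{decorated surface} is a surface with cusps, together with a horocycle at each cusp. Two horocycles at signed distance $s$ have lambda length $\exp(s/2)$. We use the following facts from \cite{pen1}; see also \cite{glsw}.

\begin{proposition} \label{penner}
The lambda lengths of an ideal triangulation are global coordinates on the space of marked decorated surfaces, and they change under flips by Ptolemy's relation. In a triangle with lambda lengths $\lambda_1, \lambda_2, \lambda_3$, the horocyclic arc between sides $1$ and $2$ has length $\lambda_3/\lambda_1\lambda_2$.

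Call a triangulation \emph{Delaunay} if the lambda lengths of each triangle are the sides of a Euclidean triangle, and the two Euclidean angles opposite each edge satisfy $\cos\alpha + \cos\alpha' \geq 0$. Every decorated surface has a Delaunay triangulation. The edges with strict inequality do not depend on the choice, they include all geodesics of least lambda length, and any triangulation containing them is Delaunay. The sets on which a given triangulation is Delaunay form a locally finite closed cover.
\end{proposition}

\subsection{Intersection theory on moduli spaces of curves}

The theorems of Kontsevich \cite{kon} and Mirzakhani \cite{mir} state that
\begin{equation} \label{volumes}
V_K = \int_{\M_{g,n}} \exp \Psi \qquad \text{and} \qquad V = \int_{\M_{g,n}} \exp(\Psi + 2\pi^2 \kappa_1).
\end{equation}
The classes $\psi_p$ are nef and $\kappa_1$ is ample \cite{cor}. If $D$ and $D'$ are nef real classes on a projective variety of dimension $m$, then the numbers $\int D^k D'^{\,m-k}$ form a log-concave sequence in $k$. This is the Khovanskii--Teissier inequality \cite[Section 1.6]{laz}.

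For $\beta = (\beta_1, \ldots, \beta_n)$, write $\langle \tau_\beta \rangle = \int_{\M_{g,n}} \prod \psi_p^{\beta_p} \geq 0$, and let $1_p$ be the $p$th unit vector. We need the following standard relations \cite{wit, kon, mir}.
\begin{gather}
\langle \tau_0 \tau_\beta \rangle = \sum_p \langle \tau_{\beta - 1_p} \rangle, \qquad \langle \tau_1 \tau_\beta \rangle = (2g-2+n) \langle \tau_\beta \rangle, \qquad \langle \tau_2 \tau_\beta \rangle = \int_{\M_{g,n}} \kappa_1 \prod_p \psi_p^{\beta_p}, \label{string} \\
15 \langle \tau_2 \tau_\beta \rangle \geq \sum_p (2\beta_p+3)(2\beta_p+1) \langle \tau_{\beta+1_p} \rangle. \label{virasoro}
\end{gather}
The inequality is the Virasoro constraint for $\langle \tau_2 \tau_\beta \rangle$, with its non-negative splitting terms omitted.

\section{Hyperbolic surfaces near the vertices of the spine} \label{spine}

Take a surface in the closed cell of $G$. Each vertex $v$ of $G$ gives a vertex of the spine. In the universal cover, this point is at a common distance $r_v$ from the three boundary lines of the hexagon of $v$. The ribs to these lines divide the angle at $v$ into three sectors. Let $2\alpha_h$ be the angle of the sector between the two lines joined by the intercostal of the half-edge $h$. Thus $\alpha_1 + \alpha_2 + \alpha_3 = \pi$.

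\begin{lemma} \label{trigonometry}
For a half-edge $h$ at the vertex $v$,
\[
\lambda_h = \cosh r_v \sin \alpha_h, \qquad \tanh w_h = \frac{\cot \alpha_h}{\sinh r_v}, \qquad \sinh w_h = \frac{\cos \alpha_h}{\sinh (a_h/2)}, \qquad \cosh w_h = \frac{\tanh r_v}{\tanh (a_h/2)}.
\]
\end{lemma}

\begin{proof}
We drop the subscripts and place $v$ at $(1,0,0)$ in the hyperboloid model. The two lines have outward unit normals $(\sinh r, \cosh r \cos\alpha, \pm \cosh r \sin\alpha)$. Their inner product gives $\cosh a = 2\cosh^2 r \sin^2\alpha - 1$, which is the first formula.

Now move a signed distance $w$ into the sector along the upper line, starting at the foot of its rib. The third coordinate of the resulting point is $\sinh r \sin\alpha \cosh w - \cos\alpha \sinh w$. It is least at the end of the intercostal, where $\tanh w = \cot\alpha/\sinh r$. Each boundary side of the hexagon is the sum of two such distances, so these distances are the numbers $w_h$. The last two formulas follow from the first two.
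\end{proof}

So $\lambda_1, \lambda_2, \lambda_3$ are the sides of a Euclidean triangle with angles $\alpha_1, \alpha_2, \alpha_3$ and circumdiameter $\cosh r_v$. Conversely, any Euclidean triangle with sides greater than $1$ determines a hexagon in this way. In particular, the formulas remain valid in a neighbourhood of the closed cell, and we may differentiate them.

Put $t_h = \tanh w_h$. The identity $\sum_{\text{cyc}} \cot\alpha_1 \cot\alpha_2 = 1$ gives
\begin{equation} \label{sigma}
t_1t_2 + t_2t_3 + t_3t_1 = \frac{1}{\sinh^2 r_v}, \qquad \text{and hence} \qquad 1 < \coth r_v < 2.
\end{equation}
One of the two halves of the edge $i$ has $w_h \geq \ell_i/2$. The last formula of Lemma~\ref{trigonometry} then shows that
\begin{equation} \label{long-edge}
\lambda_i \leq \coth \frac{\ell_i}{2}.
\end{equation}

\begin{lemma} \label{hessian}
On the closed cell, $d\ell = -H \, du$, where $H$ is the symmetric matrix of the quadratic form
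\[
\xi^t H \xi = \sum_{\text{edges } i = vv'} \sinh \ell_i \coth r_v \coth r_{v'} \, \xi_i^2 + \sum_v q_v(\xi), \qquad q_v(\xi) = \sum_{\mathrm{cyc}} t_3 (\xi_1 - \xi_2)^2.
\]
Each $q_v$ is positive semidefinite, $H$ is positive definite, and
\[
\diag(\sinh \ell_i) \leq H \leq 6 \diag(\exp \ell_i).
\]
\end{lemma}

\begin{proof}
At a vertex we have $du_1 - du_2 = \cot\alpha_1 \, d\alpha_1 - \cot\alpha_2 \, d\alpha_2$, and cyclically. It follows that
\[
d\alpha_1 = \cot\alpha_3 \, (du_1 - du_2) + \cot\alpha_2 \, (du_1 - du_3).
\]
Differentiate $\sinh w_1 = \cos\alpha_1/\sinh(a_1/2)$, using $\cosh w_1 \sinh(a_1/2) = \sinh r_v \sin\alpha_1$. This gives
\[
-dw_1 = t_1 \coth^2 \frac{a_1}{2} \, du_1 + \frac{d\alpha_1}{\sinh r_v} = t_1 \coth^2 \frac{a_1}{2} \, du_1 + t_3 (du_1 - du_2) + t_2 (du_1 - du_3).
\]
For the two halves of the edge $i$, Lemma~\ref{trigonometry} yields
\[
(t_h + t_{h'}) \coth^2 \frac{a_i}{2} = \frac{\sinh \ell_i}{\cosh w_h \cosh w_{h'} \tanh^2(a_i/2)} = \sinh \ell_i \coth r_v \coth r_{v'}.
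\]
This proves the formula for $H$.

In the variables $\xi_1 - \xi_3$ and $\xi_2 - \xi_3$, the form $q_v$ has diagonal entries $t_2+t_3$ and $t_1+t_3$, which lie in $(0,2)$. Its determinant is $1/\sinh^2 r_v$ by \eqref{sigma}. So it is positive definite in these variables, and
\begin{equation} \label{vertex-form}
q_v(\xi) \geq \frac{(\xi_1-\xi_3)^2 + (\xi_2-\xi_3)^2}{4 \sinh^2 r_v}.
\end{equation}
Since $G$ is connected and some $\ell_i$ is positive, $H$ is positive definite. The lower bound is now clear. For the upper bound, use \eqref{sigma} and $q_v(\xi) \leq 3(\xi_1^2+\xi_2^2+\xi_3^2)$ to obtain $H \leq \diag(4\sinh\ell_i + 6) \leq 6\diag(\exp\ell_i)$.
\end{proof}

In particular, the $\ell_i$ are real analytic coordinates near every point of the closed cell. The lower bound in Lemma~\ref{hessian} degenerates when an edge is short. The next lemma shows that this loss occurs only in the presence of a short cycle.

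\begin{lemma} \label{forest}
Suppose that the edges with $\ell_i < 1$ form a forest. Then all $\lambda_i$ and $r_v$ are at most $C$, and
\[
|(H^{-1})_{ij}| \leq C \exp \left( -\frac{\ell_i+\ell_j}{2} \right),
\]
where $C$ depends only on $g$ and $n$.
\end{lemma}

\begin{proof}
By \eqref{long-edge}, the edges outside the forest have $\lambda_i \leq \coth\frac12$. Applying the triangle inequality repeatedly along the forest bounds the remaining $\lambda_i$.

We claim that $\max \cosh r_v \leq \frac{2}{\sqrt3} \max \lambda_i$ throughout the closed cell. By continuity, we may assume that all $\ell_i$ are positive. Choose $v$ with $r_v$ maximal. For a half-edge $h$ at $v$, the last formula of Lemma~\ref{trigonometry} gives $|w_h| \geq |w_{h'}|$. As $w_h + w_{h'} > 0$, we conclude that $w_h > 0$. So the Euclidean triangle at $v$ is acute, and its largest angle lies in $[\frac\pi3, \frac\pi2)$. The claim follows from the first formula of Lemma~\ref{trigonometry}.

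Some edge has length at least $1$, and $G$ is connected. Therefore \eqref{vertex-form} shows that $H$ is bounded below by a positive multiple of the identity. Combining this with $H \geq \diag(\sinh\ell_i)$ gives $H^{-1} \leq C \diag(\exp(-\ell_i))$. The Cauchy--Schwarz inequality then bounds the entries of $H^{-1}$.
\end{proof}

For $S$ in the closed cell of $G$, let $\Lambda(S)$ be the decorated surface with lambda lengths $\lambda_i$ on the triangulation dual to $G$. This does not depend on the choice of $G$. Indeed, at a vertex of the spine of higher degree, Lemma~\ref{trigonometry} shows that the relevant $\lambda_i$ are the sides and diagonals of a polygon inscribed in a Euclidean circle, so they obey Ptolemy's relation. We define $\Pi(S)$ by forgetting the horocycles of $\Lambda(S)$.

\begin{lemma} \label{homeomorphism}
The map $\Pi \colon \T_{g,n}(\LL) \to \T_{g,n}(\mathbf 0)$ is a homeomorphism.
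\end{lemma}

\begin{proof}
By the third formula of Lemma~\ref{trigonometry}, $\ell_i$ has the same sign as $\cos\alpha_h + \cos\alpha_{h'}$. Propositions~\ref{cells} and \ref{penner} therefore show that $\Lambda$ is a homeomorphism from $\T$ onto the set of decorated surfaces whose Delaunay edges all have lambda length greater than $1$. Equivalently, these are the decorated surfaces on which every lambda length exceeds $1$.

Fix $Y \in \T_{g,n}(\mathbf 0)$. Its decorations are parametrised by $s \in \R^n$, in such a way that $u = u^0 + A^t s$ on any triangulation. Those in the image of $\Lambda$ form a non-empty convex open set
\[
U = \{ s \mid s_p + s_q > c_{pq} \text{ for all } p, q \},
\]
where $-c_{pq}$ is the least value of $u^0$ on a geodesic from cusp $p$ to cusp $q$. The boundary lengths of $\Lambda^{-1}(Y,s)$ define a continuous map $F \colon U \to \R_+^n$. On each closed cell, $F$ agrees with an analytic map whose derivative $-AHA^t$ is negative definite. A segment from $s$ to $s' \neq s$ divides into finitely many intervals lying in closed cells. Hence $(s'-s) \cdot (F(s') - F(s)) < 0$, and $F$ is injective.

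The map $F$ is also proper. The coordinates of $s$ are bounded below on $U$. If $s_p \to \infty$, then the lambda lengths of all arcs ending at $p$ tend to infinity uniformly, so $F_p(s) \to 0$ by \eqref{long-edge}. If $s$ approaches $\partial U$, then some intercostal has length tending to zero. The collar lemma \cite{bus}, applied to the double of the surface, then forces $|F(s)| \to \infty$.

By invariance of domain, the image of $F$ is open. It is also closed, so $F$ is a bijection. Thus exactly one surface in $\T_{g,n}(\LL)$ is sent to $Y$. A continuous bijection between manifolds of the same dimension is a homeomorphism.
\end{proof}

\section{The exact Weil--Petersson form} \label{form}

\subsection{Shear coordinates from the spine}

The main observation of this paper is that the shears of a surface split into a combinatorial part and a cusped part.

\begin{lemma} \label{shears}
On the closed cell of $G$, the shear coordinates of $S$ and $\Pi(S)$ are
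\[
z(S) = \ell - Bu \qquad \text{and} \qquad z(\Pi(S)) = -Bu.
\]
\end{lemma}

\begin{proof}
Work in the universal cover and fix a vertex $v$. Its three boundary lines are at the same distance from $v$ and have $v$ on their left. So the rays from $v$ to their forward endpoints are obtained from the three ribs by one and the same rotation about $v$. These rays therefore make the angles $2\alpha_1, 2\alpha_2, 2\alpha_3$. It follows that the ideal triangle of $v$, decorated with the three horocycles through $v$, has lambda lengths $\sin\alpha_h = \lambda_h/\cosh r_v$.

Fix one of the boundary lines. For a point $p$, let $s(p)$ be the arclength coordinate of its projection to this line and let $r(p)$ be its distance from the line. Then $b(p) = \log\cosh r(p) - s(p)$ is a Busemann function at the forward endpoint. To see this, take the line to be the imaginary axis in the upper half-plane, where $b(p) = -\log \operatorname{Im} p$.

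Suppose that $v$ lies at the corner between sides $a$ and $a+1$ of the face of this line. By Proposition~\ref{penner}, the horocycle through $v$ crosses the ideal triangle of $v$ in an arc of length $\cosh r_v \exp(-y_a(u))$. The horocycle at level $b$ therefore crosses it in an arc of length
\[
\exp(b - b(v)) \cosh r_v \exp(-y_a(u)) = \exp(b + s(v) - y_a(u)).
\]
The incircle touches the two adjacent sides on the horocycle for which this length is $1$. So both points of tangency have level $y_a(u) - s(v)$.

Along side $a$ of the face, $s$ increases by $\ell_a$. The shear is the level of the first point of tangency minus that of the second. By \eqref{telescope},
\[
z_a = \ell_a + y_{a-1}(u) - y_a(u) = \ell_a - (Bu)_a.
\]
On the decorated surface $\Lambda(S)$, normalise $b$ to vanish on the chosen horocycle. The points of tangency then have level $y_a(u)$, which gives the second formula.
\end{proof}

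We can now prove that $\omega_\LL = \Omega_K + \Pi^*\omega_{\mathbf 0}$.

\begin{proof}[Proof of Theorem~\ref{exact}]
The map $\Pi$ is analytic on closed cells by construction and is a homeomorphism by Lemma~\ref{homeomorphism}. Take two tangent vectors to $\T_{g,n}(\LL)$ at a point of the closed cell of $G$. Let $\xi, \xi'$ be the values of $du$ on them. The values of $d\ell$ are $\eta = -H\xi$ and $\eta' = -H\xi'$, and these lie in $\ker A$. By Proposition~\ref{shear-form} and Lemmas~\ref{shears} and \ref{kontsevich}, the value of $\omega_\LL$ on the two vectors is
\[
\Omega(\eta - B\xi, \eta' - B\xi') = \Omega(\eta, \eta') - 2 \, \xi \cdot \eta' + 2 \, \xi' \cdot \eta + \Omega(B\xi, B\xi').
\]
The middle terms cancel because $H$ is symmetric. The first term is the value of $\Omega_K$. The last term is the value of $\Pi^*\omega_{\mathbf 0}$, and it equals $2 \, \xi^t B \xi'$ by Lemma~\ref{kontsevich}.
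\end{proof}

\begin{example} \label{torus}
At each vertex, Lemma~\ref{trigonometry} gives $\sum_{\text{cyc}} du_1 \wedge du_2 = d\alpha_1 \wedge d\alpha_2$. So Theorem~\ref{exact} can be written as
\[
\omega_\LL = \Omega_K + 2 \sum_v d\alpha_{v,1} \wedge d\alpha_{v,2}.
\]
For $(g,n) = (1,1)$ there is one trivalent graph, and it has six automorphisms. Its two hexagons are congruent, so $\omega_L = d\ell_1 \wedge d\ell_2 + 4 \, d\alpha_1 \wedge d\alpha_2$. The edge lengths fill the simplex $\ell_1+\ell_2+\ell_3 = L/2$, of area $L^2/8$. The angles fill the set of acute triangles, of area $\pi^2/8$. The volume is therefore $\frac16 \left( \frac{L^2}{8} + \frac{\pi^2}{2} \right) = \frac{L^2 + 4\pi^2}{48}$, which is the known value.
\end{example}

\subsection{Positivity}

The two summands in Theorem~\ref{exact} are built from the same matrix $B$, and their coordinates are related by the positive definite matrix $H$. This allows them to be diagonalised together.

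\begin{proof}[Proof of Theorem~\ref{positivity}]
Put $M = H^{-1/2} B H^{-1/2}$, a skew-symmetric matrix of rank $2d$. Each tangent vector can be written uniquely as $d\ell = B H^{-1/2} \zeta$ with $\zeta \perp \ker M$, and then $du = -H^{-1/2} M \zeta$. Lemma~\ref{kontsevich} and Theorem~\ref{exact} give
\[
\Omega_K(\zeta, \zeta') = 2 \, \zeta^t M \zeta' \qquad \text{and} \qquad \Pi^*\omega_{\mathbf 0}(\zeta, \zeta') = -2 \, \zeta^t M^3 \zeta'.
\]
The space $(\ker M)^\perp$ is an orthogonal sum of $d$ invariant planes, on the $k$th of which $M^2 = -\nu_k$ for some $\nu_k > 0$. These planes are orthogonal for both forms, and on the $k$th plane $\Pi^*\omega_{\mathbf 0} = \nu_k \Omega_K$. This gives the normal form.

By Lemma~\ref{hessian}, we have $\sqrt{\nu_k} \leq \|B\| \, \|H^{-1}\| \leq 4/\sinh\delta$. Furthermore,
\[
\sum_k \nu_k = \frac12 \tr (H^{-1} B^t H^{-1} B).
\]
The function $X \mapsto \tr(X B^t X B)$ is increasing on positive semidefinite matrices. At a diagonal matrix it equals $2\sum_{i<j} B_{ij}^2 X_{ii} X_{jj}$. The two-sided estimate now follows from the two bounds in Lemma~\ref{hessian}.
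\end{proof}

\subsection{Combinatorial cycles}

Write $e_i$ for the edge lengths on $\MRG_{g,n}(\x)$, so that $\ell = Ne$. Theorem~\ref{exact} says that
\begin{equation} \label{difference}
f_N^*\omega_{N\x} - N^2\Omega_K = 2\sum_{i<j} B_{ij} \, du_i \wedge du_j, \qquad \text{where} \qquad du = -N H^{-1} de.
\end{equation}
We shall see that the term indexed by $i$ and $j$ concentrates where both of these edges are short. It is then described by the following model.

Suppose that the edges $i$ and $j$ form a path through three distinct vertices, and set every other $\lambda_k$ equal to $1$. The three Euclidean triangles have sides $(1,1,\lambda_i)$, $(\lambda_i,\lambda_j,1)$ and $(\lambda_j,1,1)$. The formula $\sinh w_h = \cos\alpha_h/\sqrt{\lambda_h^2-1}$ defines a map $\Phi(u_i,u_j) = (\ell_i,\ell_j)$. By the cosine rule, both of its components are positive exactly on the region
\[
\Delta = \{ (u_i,u_j) \mid \lambda_i > 1, \ \lambda_j > 1, \ \lambda_i^2 < 1+\lambda_j, \ \lambda_j^2 < 1+\lambda_i \}.
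\]

\begin{lemma} \label{pentagon}
The map $\Phi \colon \Delta \to \R_+^2$ is a diffeomorphism with positive Jacobian, and $\Delta$ has area $\pi^2/60$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the golden ratio. On the closure of $\Delta$, all sides lie in $[1,\varphi]$, so the triangles do not degenerate. The calculation in Lemma~\ref{hessian} shows that $-D\Phi \geq \diag(\sinh\ell_i, \sinh\ell_j)$, so the Jacobian is positive. If $\lambda_i \to 1$, then both angles opposite the edge $i$ are at most $\frac\pi3 + o(1)$, so $\ell_i \to \infty$. The same holds for $j$, and on the rest of $\partial\Delta$ a component of $\Phi$ vanishes. Hence $\Phi$ is a proper local diffeomorphism. It is a diffeomorphism because $\Delta$ is connected and $\R_+^2$ is simply connected.

By symmetry, the area of $\Delta$ is
\[
2\int_1^\varphi \log\lambda \, \frac{d\lambda}{\lambda} - 2\int_{\sqrt2}^\varphi \log(\lambda^2-1) \, \frac{d\lambda}{\lambda} = \log^2\varphi + \left[ \Li_2(t) + \frac12 \log^2 t \right]_{t=\varphi^{-2}}^{t=1/2},
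\]
where $t = \lambda^{-2}$. The classical values $\Li_2(\frac12) = \frac{\pi^2}{12} - \frac12\log^2 2$ and $\Li_2(\varphi^{-2}) = \frac{\pi^2}{15} - \log^2\varphi$ give $\frac{\pi^2}{60}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{expansion}]
For part (a), view the cell as a face of the closed cell of a trivalent graph. The edges of length zero form a forest, and $de_k = 0$ for these edges. All other edges have $\ell_k \geq N\delta \geq 1$. By Lemma~\ref{forest}, each $du_i/N$ has coefficients $O(\exp(-N\delta/2))$, and the result follows from \eqref{difference}.

For part (b), we first note that a non-empty cell with $k$ edges has dimension $k-n$. Otherwise its perimeter map would not be surjective, so there would be a non-zero $y \in \R^n$ with $y_p + y_q = 0$ whenever the faces $p$ and $q$ meet along an edge. All the $|y_p|$ would be equal and we would have $y \cdot \x = 0$, contrary to hypothesis.

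The statement is local, so we may work with marked graphs and treat one term of \eqref{difference} on one closed top-dimensional cell. On the support of $\phi$, the lengths of cycles are bounded away from zero. So Lemma~\ref{forest} applies there for large $N$, and
\[
du_i \wedge du_j = N^2 \sum_{a<b} m_{ab} \, de_a \wedge de_b, \qquad \text{where} \qquad |m_{ab}| \leq C \exp\left( -\frac{\ell_i+\ell_j+\ell_a+\ell_b}{2} \right).
\]
Here $m_{ab}$ is the minor of $H^{-1}$ with rows $i,j$ and columns $a,b$. If $|B_{ij}| = 2$, then the edges $i$ and $j$ form a cycle and this term tends to zero. So suppose that $|B_{ij}| = 1$, in which case they form a path through three distinct vertices.

On the $i$th and $j$th columns of $B$, the forms $\Omega_K$ and $de_i \wedge de_j$ take the values $2B_{ij}$ and $1$ respectively. By Lemma~\ref{kontsevich}, the symplectic complement of these two vectors is $\{de_i = de_j = 0\}$. Hence $e_i, e_j$ extend to affine coordinates $(e_i, e_j, \mathbf y)$ on the cell. Moreover, $B_{ij} \, de_i \wedge de_j \wedge \Omega_K^{d-1}$ is a positive multiple of $\Omega_K^d$.

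Change variables in the integral of $du_i \wedge du_j \wedge \phi$ from $(e_i,e_j)$ to $(\ell_i,\ell_j)$. This absorbs the factor $N^2$. The integrand is then dominated by a constant times $\exp(-(\ell_i+\ell_j)/2)$, with $\mathbf y$ in a bounded set. Fix $\ell_i, \ell_j > 0$ and $\mathbf y$. If $(0,0,\mathbf y)$ is not in the closed cell, then the integrand is eventually zero. By the dimension count above, almost every other $\mathbf y$ has $e_k > 0$ for all $k \neq i,j$. For such $\mathbf y$ we have $\ell_k \to \infty$, so only the minor $m_{ij}$ can have a non-zero limit.

To find this limit, note that $\lambda_k \to 1$ for $k \neq i,j$ by \eqref{long-edge}. By Lemma~\ref{forest}, $\lambda_i$ and $\lambda_j$ are bounded and the Euclidean triangles do not degenerate. As in the proof of Lemma~\ref{pentagon}, neither $\lambda_i$ nor $\lambda_j$ can approach $1$ while $\ell_i$ and $\ell_j$ are fixed. Therefore $(u_i,u_j) \to \Phi^{-1}(\ell_i,\ell_j)$, and the $2 \times 2$ block of $H$ indexed by $i,j$ tends to $-D\Phi$. The off-diagonal entries of $H$ are bounded, while the entries of $H^{-1}$ outside this block tend to zero. So the corresponding block of $H^{-1}$ tends to $-(D\Phi)^{-1}$, and $m_{ij} \to 1/\det D\Phi$.

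By Lemma~\ref{pentagon}, the integral of $1/\det D\Phi$ over $(\ell_i,\ell_j) \in \R_+^2$ is $\pi^2/60$. Dominated convergence now gives
\[
\int 2B_{ij} \, du_i \wedge du_j \wedge \phi \; \longrightarrow \; \frac{\pi^2}{30} \int_{\{e_i = e_j = 0\}} \phi.
\]
A vertex of degree five has five trivalent expansions, so each top-dimensional cell of $W$ occurs five times on the right. The total coefficient is $\pi^2/6$.
\end{proof}

\section{Applications to volumes and random surfaces} \label{applications}

\subsection{Comparison of volumes}

Since $J > 1$, the distance between $\mu_{WP}$ and $\mu_K$ is just the difference of their total masses. By \eqref{volumes}, this turns the first two parts of Theorem~\ref{measures} into inequalities between intersection numbers.

\begin{proof}[Proof of Theorem~\ref{measures}, parts (a) and (b)]
Theorem~\ref{positivity} gives $\int |J-1| \, dQ_\LL = V/V_K - 1$. Put $I_m = \int_{\M_{g,n}} \kappa_1^m \Psi^{d-m}$, so that
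\[
I_0 = d! \, V_K, \qquad \epsilon = 2\pi^2 d \, \frac{I_1}{I_0}, \qquad \frac{V}{V_K} = \sum_{m=0}^d \binom{d}{m} (2\pi^2)^m \frac{I_m}{I_0}.
\]
The numbers $I_m$ are positive, since $I_0 > 0$ and $\kappa_1 - c\Psi$ is nef for small $c > 0$. They are also log-concave, so $I_m/I_0 \leq (I_1/I_0)^m$. Hence
\[
1 + \epsilon \leq \frac{V}{V_K} \leq \left( 1 + \frac{\epsilon}{d} \right)^d \leq \exp(\epsilon),
\]
which proves part (a).

For $|\beta| = d$, put $c_\beta = \langle \tau_\beta \rangle \prod (L_p^2/2)^{\beta_p}/\beta_p!$, so that $\sum c_\beta = V_K$. By \eqref{string} and \eqref{virasoro},
\[
\frac{15 \, I_1}{(d-1)!} \geq \sum_{|\beta|=d} c_\beta \sum_p \frac{(2\beta_p+1)(2\beta_p-1) \, 2\beta_p}{L_p^2} \geq 6 \sum_{|\beta|=d} c_\beta \sum_p \frac{\beta_p^3}{L_p^2} \geq 6 V_K \frac{d^3}{|\LL|^2}.
\]
The last step is H\"older's inequality. This is the lower bound in part (b).

For the upper bound, consider the numbers $K_m = \int_{\M_{g,n+1}} \psi_{n+1}^m \Psi^{d+1-m}$, where $\Psi$ is still the sum over the first $n$ marked points. By \eqref{string}, we have $K_1 = (2g-2+n) I_0$ and $K_2 = I_1$. The string equation and the Cauchy--Schwarz inequality give
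\[
\frac{K_0}{(d+1)!} = \sum_{|\beta|=d} c_\beta \sum_p \frac{L_p^2}{2(\beta_p+1)} \geq V_K \frac{|\LL|^2}{2(d+n)}.
\]
The Khovanskii--Teissier inequality $K_0 K_2 \leq K_1^2$ now yields
\[
\epsilon \leq \frac{4\pi^2 d \, (2g-2+n)^2 (d+n)}{(d+1) \, |\LL|^2} \leq \frac{4\pi^2 d (d+1)(2d+3)}{|\LL|^2} \leq 40\pi^2 \frac{d^3}{|\LL|^2}.
\]
Here we have used $2g-2+n \leq d+1$ and $n \leq d+3$.
\end{proof}

\subsection{Total variation distance}

Normalising the measures could in principle bring them much closer together. To exclude this when $\epsilon$ is small, we show that the excess mass of $\mu_{WP}$ lies on a rare set of graphs. Let $m_\LL(s,t)$ be the expected number, under $Q_\LL$, of ordered pairs of edges $(i,j)$ with $B_{ij} \neq 0$, $\ell_i \leq s$ and $\ell_j \leq t$. In the rest of the paper, $C$ denotes an absolute constant which may change from line to line.

\begin{lemma} \label{pairs}
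For all $s,t > 0$, we have $m_\LL(s,t) \leq C \epsilon s t$.
\end{lemma}

\begin{proof}
The lower bound in Theorem~\ref{positivity} gives
\[
m_\LL(1,1) \leq C \int (J-1) \, dQ_\LL \leq C (\exp(\epsilon) - 1).
\]

Next, let $s \geq 1$. Each top-dimensional cell is a bounded polytope on which $\mu_K$ is a multiple of Lebesgue measure. Fix an edge $j$ whose column in $B$ is non-zero, and foliate the cell by segments parallel to this column. Along such a segment $\sigma$, the length $\ell_j$ is constant. The only lengths that vary are the $\ell_i$ with $B_{ij} \neq 0$. There are at most four of them, and each varies with speed $1$ or $2$. One of them vanishes at each end of $\sigma$, so it is at most $1$ within distance $\frac12$ of that end. Writing $|\cdot|$ for length along $\sigma$, we obtain
\[
\sum_{i \,:\, B_{ij} \neq 0} |\{\ell_i \leq s\}| \leq 4 \min(|\sigma|, s) \leq 4s \min(|\sigma|, 1) \leq 4s \sum_{i \,:\, B_{ij} \neq 0} |\{\ell_i \leq 1\}|.
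\]
Integrating over the segments with $\ell_j \leq t$ and summing over $j$ and the cells gives $m_\LL(s,t) \leq 4s \, m_\LL(1,t)$. By symmetry, $m_\LL(s,t) \leq 16 st \, m_\LL(1,1)$ whenever $s,t \geq 1$.

Finally, scaling by $N$ carries $Q_\LL$ to $Q_{N\LL}$. For arbitrary $s,t > 0$ and large $N$, it follows that
\[
m_\LL(s,t) = m_{N\LL}(Ns,Nt) \leq C N^2 st \left( \exp(\epsilon/N^2) - 1 \right).
\]
Letting $N \to \infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{measures}, part (c)]
Put $R = V/V_K$. The density of $P_\LL$ with respect to $Q_\LL$ is $J/R$, so
\begin{equation} \label{tv}
\dTV(P_\LL, Q_\LL) = \int \left( 1 - \frac{J}{R} \right)_+ dQ_\LL = 1 - \frac1R - \frac1R \int \big( \min(J,R) - 1 \big) \, dQ_\LL.
\end{equation}
The last integrand is non-negative, and part (a) gives $\epsilon - \epsilon^2 \leq 1 - 1/R \leq \epsilon$. This proves the upper bound.

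Now suppose that $\epsilon \leq \frac12$. We have $J \leq \exp(\sum\nu_k)$ and $R \leq \exp(\epsilon)$. By the upper bound in Theorem~\ref{positivity},
\[
\min(J,R) - 1 \leq 2 \min \left( \sum_k \nu_k, \epsilon \right) \leq 8 \sum_{i<j, \; B_{ij} \neq 0} \min \left( \frac{1}{\sinh\ell_i \sinh\ell_j}, \epsilon \right).
\]
For $T \geq 2$, let $E(T)$ be the expected number of pairs in this sum with $\sinh\ell_i \sinh\ell_j \leq T$, and put $k_0 = \lceil \log T \rceil$. If the longer edge of such a pair has length in $(k,k+1]$, then the other has length at most $T/\sinh k$. Lemma~\ref{pairs} therefore gives
\[
E(T) \leq m_\LL(k_0,k_0) + \sum_{k \geq k_0} m_\LL \left( \frac{T}{\sinh k}, k+1 \right) \leq C \epsilon \log^2 T.
\]
Consequently,
\[
\int \big( \min(J,R) - 1 \big) \, dQ_\LL \leq 8 \int_0^\epsilon E(1/t) \, dt \leq C \epsilon^2 \log^2 \epsilon.
\]
Substituting this into \eqref{tv} gives the lower bound.
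\end{proof}

\end{document}
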